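# On the weights of automorphic forms on the stack of $G$-zips

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix a connected reductive group $G$ in characteristic $p$, a Steinberg endomorphism $\sigma$ and a standard Levi subgroup $L$. The zip cone is spanned by the weights of the non-zero automorphic forms on the associated stack of $G$-zips. It is conjectured to govern the weights of mod $p$ automorphic forms on Shimura varieties. We determine this cone for all $(G,\sigma,L)$, in terms of tensor products of complex representations of $L$. We also prove Koskivirta's conjecture that the ring of these forms is finitely generated. Closed formulas follow for $\mathrm{Sp}_8$, for inert unitary groups of signature $(n-1,1)$ and for even orthogonal groups.

## 1. Introduction

Suppose $G$ is connected and reductive over an algebraically closed field $k$ of characteristic $p>0$. To a Steinberg endomorphism $\sigma$ and a standard Levi subgroup $L$, Pink, Wedhorn and Ziegler [PWZ] attach a quotient stack $[E\backslash G]$, the stack of $G$-zips. Each weight $\lambda$ which is dominant for $L$ defines a vector bundle on it. The sections of these bundles form a graded ring $R_{\rm zip}$, and the weights occurring in this ring span the *zip cone* $\mathcal C_{\rm zip}$.

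The interest of this cone is arithmetic. At a prime of good reduction, the special fibre of a Shimura variety of Hodge type maps smoothly to a stack of $G$-zips [Zh]. Hence every integral point of $\mathcal C_{\rm zip}$ has a multiple which is the weight of a non-zero mod $p$ automorphic form. The cone conjecture of Goldring and Koskivirta [GK18] predicts that no other weights occur. For Hilbert modular varieties, see also Diamond and Kassaei [DK].

The cone itself has been computed only in special cases. Koskivirta [Ko19] found it for $\mathrm{Sp}_6$ and conjectured that $R_{\rm zip}$ is always finitely generated. In [Ko24] he proved finite generation for the part coming from line bundles, and for the whole ring in some cases. Imai and Koskivirta [IK] described the sections through the action of a finite group together with a filtration. Goldring, Imai and Koskivirta [GIK] showed that $\mathcal C_{\rm zip}$ contains the Griffiths–Schmid cone, and classified the data of *Hasse type*, for which it is spanned by the weights of partial Hasse invariants. Some unitary groups of rank at most four are treated in [IK, GK22]. We know of no earlier description valid in general.

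Our method comes from the cohomology of finite groups of Lie type. Under $\sigma$-twisted conjugation, $k[G]$ is the module $\operatorname{Ind}_{G(\sigma)}^Gk$, and it is filtered by modules $\mathrm H^0(\nu)\otimes\mathrm H^0(\nu^*)^{(\sigma)}$. This filtration was developed by Bendel, Nakano and Pillen; see [BNP+, Proposition 3.1.2]. Radu [Ra] truncates it and examines one factor at a time to study extensions for the Ree groups. We apply the same idea to the zip group $E$. In cohomological applications, passing from a factor back to the whole module requires bounds on weights. For a cone we may take powers, and geometric reductivity then removes the obstruction. The graded algebra used for this is due to Grosshans [Gr92].

Write $V_{\mathbb C}(\lambda)$ for the irreducible module of the complex group with the root datum of $L$. Our main result is that a weight $\lambda$ lies in $\mathcal C_{\rm zip}$ if and only if
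$$V_{\mathbb C}(N\lambda)\subseteq V_{\mathbb C}(\eta)\otimes V_{\mathbb C}(\sigma^*\eta)^*$$
for some $N\ge1$ and some weight $\eta$ **dominant for $G$**. There is no restriction on $p$ or on the type, and $\sigma$ may be an exceptional isogeny. The occurrence of constituents up to scaling is decided by known inequalities [Kl, KT, BK], so this gives $\mathcal C_{\rm zip}$ as the projection of an explicit polyhedral cone.

The paper is organised as follows. Section 2 fixes conventions and states the results we quote. Section 3 proves finite generation (Theorem 3.1.1) and the description of the cone (Theorem 3.2.2). It also shows that the cone shrinks as $q$ grows (Corollary 3.3.1).

Section 4 treats classical groups. For $\mathrm{Sp}_{2n}$, the cone consists of the spectra of the matrices $A-qB$, with $A,B$ positive semidefinite and isospectral. We derive its inequalities for $n=4$ (Theorem 4.1.3). We then give closed formulas, in every rank, for inert unitary groups of signature $(n-1,1)$ (Theorem 4.2.2) and for even orthogonal groups (Theorem 4.3.1).

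We do not prove the cone conjecture for Shimura varieties, although our results make its prediction explicit. We also determine only the cone, and not the exact monoid of weights.

## 2. Preliminaries

### 2.1. Notation

Throughout, $\sigma:G\to G$ is an endomorphism some power of which is a Frobenius map. Choose a $\sigma$-stable maximal torus $T$ and a $\sigma$-stable Borel subgroup $B\supseteq T$. The roots of $B$ are taken to be negative. We write $X$ for the character group of $T$, $X_+$ for the dominant weights and $\Pi$ for the simple roots. The real cone spanned by $X_+$ is $X_{+,\mathbb R}\subseteq X_{\mathbb R}$.

The map $\sigma^*:X\to X$ preserves $X_+$. If $\sigma$ is the Frobenius map of an $\mathbb F_q$-structure, then $\sigma^*=q\theta$, where $\theta$ has finite order and permutes $\Pi$.

Fix $I\subseteq\Pi$, with Levi subgroup $L$ and Weyl group $W_I$. Let $P=LB$, and let $P^+$ be the opposite parabolic subgroup. Put
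$$M=\sigma(L),\qquad Q=\sigma(P^+).$$
The unipotent radicals of $P$, $Q$ and $B\cap L$ are denoted by $R_P$, $R_Q$ and $U_L$. Let $w_0$ and $w_I$ be the longest elements of the Weyl groups of $G$ and $L$, and set
$$\eta^*=-w_0\eta,\qquad \lambda^\dagger=-w_I\lambda .$$

The induced modules for $G$, $L$ and $M$ are $\mathrm H^0(\eta)$, $\mathrm H^0_L(\lambda)$ and $\mathrm H^0_M(\eta)$. For an $M$-module $N$, its pull-back along $\sigma:L\to M$ is $N^{(\sigma)}$. For $\eta\in X_+$, [Ja, II.2.11 and II.5.21] gives
$$\mathrm H^0(\eta)^{R_Q}\cong\mathrm H^0_M(\eta),\qquad \mathrm H^0(\eta^*)^{R_P}\cong\mathrm H^0_L(\eta^\dagger).\tag{2.1.1}$$
The second isomorphism is obtained from the statement for positive unipotent radicals by conjugating with $w_0$.

### 2.2. The zip group

The zip group is
$$E=(R_P\times R_Q)\rtimes L\subseteq G\times G,$$
where $L$ is embedded by $\ell\mapsto(\ell,\sigma(\ell))$. The group $G\times G$ acts on $k[G]$ by $((x,y)f)(g)=f(x^{-1}gy)$. The automorphic forms of weight $\lambda$ on $[E\backslash G]$ are the elements of
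$$S(\lambda)=\big(k[G]\otimes\mathrm H^0_L(\lambda)\big)^E .$$
With these conventions, the Hodge line bundle in the Siegel case has weight $(-1,\dots,-1)$.

Let $E_1=(R_P\times R_Q)\rtimes U_L$. This group is normalised by $T\subseteq L\subseteq E$. For any $G\times G$-module $N$, Frobenius reciprocity gives
$$\big(N\otimes\mathrm H^0_L(\lambda)\big)^E\cong (N^{E_1})_{-\lambda},\tag{2.2.1}$$
where the subscript denotes a $T$-weight space. Thus
$$R_{\rm zip}=\bigoplus_\lambda S(\lambda)=k[G]^{E_1}.$$

This ring is a domain, so $\{\lambda:S(\lambda)\neq0\}$ is a monoid. The zip cone $\mathcal C_{\rm zip}\subseteq X_{\mathbb R}$ is the convex cone which it spans. A weight $\lambda\in X$ lies in $\mathcal C_{\rm zip}$ exactly when $S(N\lambda)\ne0$ for some $N\ge1$.

#### Invariant theory

In the following three results, algebras are commutative and actions are rational.

**(I1)** Let $H$ be reductive, and let $\pi:A\to A'$ be a surjective homomorphism of $H$-algebras. Every element of $(A')^H$ has a positive power in $\pi(A^H)$. This is a consequence of Haboush's theorem; see [MFK, Appendix to Chapter 1].

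**(I2)** Let $H$ be reductive, and let $R$ be the unipotent radical of a parabolic subgroup. If $A$ is a finitely generated $H$-algebra, then $A^R$ is finitely generated [Gr83; Gr97, §§9, 16].

**(I3)** There is an exhaustive multiplicative filtration $F_0\subseteq F_1\subseteq\cdots$ of $k[G]$ by $G\times G$-submodules for which $\operatorname{gr}k[G]$ is a domain and
$$\operatorname{gr}k[G]\cong\bigoplus_{\eta\in X_+}\mathrm H^0(\eta^*)\boxtimes\mathrm H^0(\eta)$$
as a module. Each summand lies in a single degree. This is the filtration of Donkin and Koppinen [Ja, II.4.20], indexed by height as in [Gr92; Gr97, §15].

#### The tensor cone

For $I$-dominant weights $\lambda,\xi,\xi'$, put
$$c(\lambda,\xi,\xi')=\dim\big(\mathrm H^0_L(\lambda)\otimes\mathrm H^0_L(\xi^\dagger)\otimes\mathrm H^0_L(\xi')\big)^L .$$
Tensor products of induced modules have good filtrations [Ja, II.4.21], so this number depends only on characters. It is therefore the multiplicity of $V_{\mathbb C}(\lambda)$ in $V_{\mathbb C}(\xi)\otimes V_{\mathbb C}(\xi')^*$.

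The triples with $c(\lambda,\xi,\xi')\neq0$ form a finitely generated monoid. They span a rational polyhedral cone $\mathcal T_L\subseteq X_{\mathbb R}^3$, for which [BK] gives a finite list of defining inequalities.

We also need the description of $\mathcal T_L$ by eigenvalues. Let $\mathfrak k$ be the Lie algebra of a compact form of $L$, and identify $X_{\mathbb R}$ with a Cartan subalgebra of $\mathfrak k$. For $A\in\mathfrak k$, let $\operatorname{sp}A$ be the $I$-dominant element conjugate to $A$. Then
$$\mathcal T_L=\{(\operatorname{sp}(A-B),\operatorname{sp}A,\operatorname{sp}B):A,B\in\mathfrak k\}.\tag{2.2.2}$$
The survey [Ku] contains these facts. For $\mathrm{GL}_n$ we use Hermitian matrices, and $\operatorname{sp}A$ is the list of eigenvalues in decreasing order.

## 3. The zip cone

### 3.1. Filtering $k[G]$

Finite generation follows by taking invariants in two stages.

**Theorem 3.1.1.** *The algebra $R_{\rm zip}$ is finitely generated. In particular, $\mathcal C_{\rm zip}$ is a rational polyhedral cone.*

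*Proof.* The group $R_P\times R_Q$ is the unipotent radical of a parabolic subgroup of $G\times G$. By (I2), the algebra $\mathcal A=k[G]^{R_P\times R_Q}$ is finitely generated. The reductive group $L$ acts rationally on $\mathcal A$ through $\ell\mapsto(\ell,\sigma(\ell))$. A second application of (I2) shows that $R_{\rm zip}=\mathcal A^{U_L}$ is finitely generated. ∎

**Remark 3.1.2.** If $M=L$, then $R_PLR_Q$ is dense in $G$, so restriction embeds $\mathcal A$ in $k[L]$. By Lang's theorem, $k[L]$ is the $L$-module $\operatorname{Ind}_{L(\sigma)}^Lk$. Thus $\mathcal A$ plays the part of the truncated induced module of [Ra]. The relevant weights are now those dominant for $G$.

The group $E_1$ is not reductive. Nevertheless, its invariants can be lifted up to powers along maps which are equivariant for $G\times G$.

**Lemma 3.1.3.** *Let $H$ be reductive and $H_1$ a closed subgroup. Let $\pi:A\to A'$ be a surjective homomorphism of $H$-algebras. Then every element of $(A')^{H_1}$ has a positive power in $\pi(A^{H_1})$.*

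*Proof.* By the tensor identity and Frobenius reciprocity, evaluation at the identity is an algebra isomorphism
$$(A\otimes k[H]^{H_1})^H\longrightarrow A^{H_1},$$
natural in $A$. Apply (I1) to the surjection $A\otimes k[H]^{H_1}\to A'\otimes k[H]^{H_1}$. ∎

For $\lambda$ $I$-dominant and $\eta\in X_+$, define
$$D(\lambda,\eta)=\big(\mathrm H^0_L(\lambda)\otimes\mathrm H^0_L(\eta^\dagger)\otimes\mathrm H^0_M(\eta)^{(\sigma)}\big)^L .$$

**Proposition 3.1.4.** *Let $\lambda$ be $I$-dominant.*

*(a) If $S(\lambda)\neq0$, then $D(\lambda,\eta)\ne0$ for some $\eta\in X_+$.*

*(b) If $D(\lambda,\eta)\neq0$ for some $\eta\in X_+$, then $S(N\lambda)\neq0$ for some $N\geq1$.*

*Proof.* Take the invariants of each summand in (I3), first under $R_P\times R_Q$ and then under $L$. By (2.1.1) and (2.2.1),
$$\big((\operatorname{gr}k[G])^{E_1}\big)_{-\lambda}\cong\bigoplus_{\eta\in X_+}D(\lambda,\eta).\tag{3.1.1}$$

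(a) Let $f\in k[G]^{E_1}$ be non-zero of weight $-\lambda$, and let $n$ be least with $f\in F_n$. The image of $f$ in $F_n/F_{n-1}$ is a non-zero element of the left side of (3.1.1).

(b) A non-zero element of $D(\lambda,\eta)$ gives a non-zero $E_1$-invariant $b\in F_n/F_{n-1}$ of weight $-\lambda$, for some $n$. Form the Rees algebra
$$\mathcal R=\bigoplus_{j\ge0}F_jz^j\subseteq k[G][z].$$
The natural map $\pi:\mathcal R\to\operatorname{gr}k[G]$ is a surjection of graded $G\times G$-algebras. By Lemma 3.1.3, $b^N=\pi(a)$ for some $N\ge1$ and some $a\in\mathcal R^{E_1}$.

The algebra $\mathcal R^{E_1}$ is graded by degree in $z$ and by $T$-weight, and $\pi$ respects both gradings. We may therefore assume that $a=fz^{Nn}$, where $f\in k[G]^{E_1}$ has weight $-N\lambda$. Since $\operatorname{gr}k[G]$ is a domain, $b^N\ne0$. Hence $f$ is a non-zero element of $S(N\lambda)$. ∎

### 3.2. Removing the twist

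The space $D(\lambda,\eta)$ still involves a twisted module. Taking one more power replaces it by an induced module.

**Lemma 3.2.1.** *There is a power $N$ of $p$ such that, for all $I$-dominant $\lambda$ and all $\eta\in X_+$,*
$$D(\lambda,\eta)\ne0\ \Longrightarrow\ c(\lambda,\eta,\sigma^*\eta)\ne0\ \Longrightarrow\ D(N\lambda,N\eta)\neq0 .$$

*Proof.* Realise $\mathrm H^0_L(\xi)$ as the space of $f\in k[L]$ satisfying $f(\ell b)=\xi(b)^{-1}f(\ell)$ for $b\in B\cap L$. Do the same for $M$.

The map $\sigma:L\to M$ is surjective and carries $B\cap L$ onto $B\cap M$. Hence $f\mapsto f\circ\sigma$ embeds $\mathrm H^0_M(\eta)^{(\sigma)}$ in $\mathrm H^0_L(\sigma^*\eta)$. This proves the first implication.

Some power of $\sigma$ is a Frobenius map. So there is a power $N$ of $p$ such that every $N$th power in $k[G]$ factors through $\sigma$. By restriction, every $N$th power in $k[L]$ has the form $h\circ\sigma$ with $h\in k[M]$.

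Now let $b$ be a non-zero invariant in
$$\mathrm H^0_L(\lambda)\otimes\mathrm H^0_L(\eta^\dagger)\otimes\mathrm H^0_L(\sigma^*\eta),$$
regarded as a function on $L\times L\times L$. Raising to the $N$th power is additive. Thus
$$b(\ell_1,\ell_2,\ell_3)^N=b'(\ell_1,\ell_2,\sigma(\ell_3))$$
for a non-zero regular function $b'$ on $L\times L\times M$.

By surjectivity of $\sigma$, the function $b'$ transforms under the three Borel subgroups according to $N\lambda$, $N\eta^\dagger$ and $N\eta$. For the same reason it is invariant under left translation by $(\ell,\ell,\sigma(\ell))$. So $b'\in D(N\lambda,N\eta)$. ∎

**Theorem 3.2.2.** *For every $(G,\sigma,L)$,*
$$\mathcal C_{\rm zip}=\{\lambda\in X_{\mathbb R}:(\lambda,\eta,\sigma^*\eta)\in\mathcal T_L\text{ for some }\eta\in X_{+,\mathbb R}\}.$$
*Equivalently, $\mathcal C_{\rm zip}$ consists of the elements $\operatorname{sp}(A-B)$, where $A,B\in\mathfrak k$ satisfy*
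$$\operatorname{sp}A\in X_{+,\mathbb R},\qquad \operatorname{sp}B=\sigma^*(\operatorname{sp}A).$$

*Proof.* Call the right side $\mathcal C$. It is the projection of the rational polyhedral cone
$$\widetilde{\mathcal C}=\{(\lambda,\eta):\eta\in X_{+,\mathbb R},\ (\lambda,\eta,\sigma^*\eta)\in\mathcal T_L\}.$$
If $S(\lambda)\neq0$, then Proposition 3.1.4(a) and Lemma 3.2.1 give $\lambda\in\mathcal C$. Hence $\mathcal C_{\rm zip}\subseteq\mathcal C$.

Conversely, $\widetilde{\mathcal C}$ is spanned by its integral points. Each of these has a positive multiple $(\lambda,\eta)$ with $c(\lambda,\eta,\sigma^*\eta)\ne0$. By Lemma 3.2.1 and Proposition 3.1.4(b), some positive multiple of $\lambda$ is the weight of a non-zero form. Hence $\mathcal C\subseteq\mathcal C_{\rm zip}$.

The last assertion follows from (2.2.2). ∎

**Remark 3.2.3.** Taking $A$ and $B$ in the Cartan subalgebra shows that the $I$-dominant conjugate of $\eta-w\sigma^*\eta$ lies in $\mathcal C_{\rm zip}$, for all $\eta\in X_+$ and $w\in W_I$. The choice $w=w_I$ gives the weights of the partial Hasse invariants.

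### 3.3. Dependence on $q$

Fix the root datum, the subset $I$ and the automorphism $\theta$. For real $q>1$, let $\mathcal C(q)$ be the cone of Theorem 3.2.2 with $\sigma^*=q\theta$. The Griffiths–Schmid cone is
$$\mathcal C_{\rm GS}=\{\xi^\dagger:\xi\in X_{+,\mathbb R}\}.$$
Choose a Euclidean norm on $X_{\mathbb R}$ invariant under the Weyl group and $\theta$.

**Corollary 3.3.1.**

*(a) If $1<q<q'$, then $\mathcal C_{\rm GS}\subseteq\mathcal C(q')\subseteq\mathcal C(q)$.*

*(b) Every $\lambda\in\mathcal C(q)$ is at distance at most $|\lambda|/(q-1)$ from $\mathcal C_{\rm GS}$.*

*(c) There is a finite system of linear inequalities, with coefficients in $\mathbb Z[q]$, which defines $\mathcal C(q)$ for all sufficiently large $q$.*

The inclusion of $\mathcal C_{\rm GS}$ is the theorem of [GIK] mentioned in the introduction.

*Proof.* (a) The operator $(q\theta-1)^{-1}=\sum_{j\ge1}(q\theta)^{-j}$ preserves $X_{+,\mathbb R}$. Also, $\mathcal T_L$ contains $(0,\zeta,\zeta)$ and $(\xi^\dagger,0,\xi)$ for dominant $\zeta$ and $\xi$.

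Taking $\zeta=(q\theta-1)^{-1}\xi$ and adding these two triples gives $(\xi^\dagger,\zeta,q\theta\zeta)\in\mathcal T_L$. So $\mathcal C_{\rm GS}\subseteq\mathcal C(q)$ for every $q>1$.

Next suppose that $(\lambda,\eta,q'\theta\eta)\in\mathcal T_L$ with $\eta$ dominant. Put $\zeta=(q'-q)(q\theta-1)^{-1}\theta\eta$. Adding $(0,\zeta,\zeta)$ gives
$$(\lambda,\ \eta+\zeta,\ q\theta(\eta+\zeta))\in\mathcal T_L .$$

(b) A highest weight in a tensor product is the highest weight of one factor plus a weight of the other. So if $(\lambda,\eta,q\theta\eta)\in\mathcal T_L$, then $|\lambda-(q\theta\eta)^\dagger|\le|\eta|$. This forces $|\lambda|\ge(q-1)|\eta|$, and the assertion follows.

(c) Eliminate $\eta$ from the inequalities defining $\widetilde{\mathcal C}$ by the Fourier–Motzkin procedure. The procedure depends on the signs of finitely many polynomials in $q$, and these signs are constant for large $q$. ∎

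## 4. The classical groups

In this section $\sigma$ is the Frobenius map of an $\mathbb F_q$-structure.

### 4.1. Symplectic groups

Let $G=\mathrm{Sp}_{2n}$ and $L=\mathrm{GL}_n$, and write $\mathcal C_n$ for the zip cone. Here $\sigma^*=q$, and $\eta$ is dominant for $G$ when $\eta_1\ge\dots\ge\eta_n\ge0$. Theorem 3.2.2 takes the following form.

**Theorem 4.1.1.** *The cone $\mathcal C_n$ is the set of spectra of the matrices $A-qB$, where $A$ and $B$ are positive semidefinite Hermitian $n\times n$ matrices with the same spectrum.*

Let $\Lambda=A-qB$ have spectrum $\lambda$, and let $\eta$ be the common spectrum of $A$ and $B$. Taking traces, and using $A\ge\Lambda$ and $qB\ge-\Lambda$, we obtain
$$\sum_i\lambda_i+(q-1)\sum_i\eta_i=0,\qquad \eta_i\ge\lambda_i,\qquad q\eta_i\ge-\lambda_{n+1-i}.\tag{4.1.1}$$

We also use the Lidskii–Wielandt inequality [Fu]. If Hermitian matrices $Y$, $Z$ and $Y+Z$ have spectra $y$, $z$ and $s$, and $J\subseteq\{1,\dots,n\}$ has $r$ elements, then
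$$\sum_{j\in J}s_j\ge\sum_{j\in J}y_j+z_{n-r+1}+\dots+z_n.\tag{4.1.2}$$

**Proposition 4.1.2.** *Let $n\ge2$, and put*
$$f_+(\lambda)=q^{n-1}\lambda_1+\sum_{i=2}^nq^{i-2}\lambda_i,\qquad f_-(\lambda)=\sum_{i=1}^{n-1}q^i\lambda_i+\lambda_n .$$
*Both forms are non-positive on $\mathcal C_n$. Conversely, a weakly decreasing $\lambda$ lies in $\mathcal C_n$ in each of the following cases:*

*(i) $\lambda_2\le0$ and $f_+(\lambda)\le0$;*

*(ii) $\lambda_{n-1}\ge0$ and $f_-(\lambda)\le0$.*

*Proof.* Set $t_j=\eta_j+\dots+\eta_n$. For $2\le j\le n-1$, apply (4.1.2) with $J=\{j,\dots,n-1\}$ to $A=\Lambda+qB$ and to $qB=-\Lambda+A$. Since $\eta_n\ge0$, this gives
$$t_j\ge\lambda_j+\dots+\lambda_{n-1}+qt_{j+1},\qquad qt_j\ge-(\lambda_2+\dots+\lambda_{n+1-j})+t_{j+1}.$$
Descending induction from $t_n\ge0$ yields, respectively,
$$(q-1)t_2\ge\sum_{i=2}^{n-1}(q^{i-1}-1)\lambda_i,\qquad (q-1)t_2\ge\sum_{i=2}^{n-1}(q^{i-n}-1)\lambda_i .$$
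Substitute the first bound, with $\eta_1\ge-\lambda_n/q$, into the trace identity in (4.1.1). This gives $f_-(\lambda)\le0$. The second bound, with $\eta_1\ge\lambda_1$, gives $f_+(\lambda)\le0$.

For the converse, read indices modulo $n$ and put
$$a_i=-\frac1{q^n-1}\sum_{j=0}^{n-1}q^j\lambda_{i+j}.$$
Then $\lambda_i=a_i-qa_{i+1}$. By Theorem 4.1.1, applied to $\operatorname{diag}(a_i)$ and $\operatorname{diag}(a_{i+1})$, it suffices to show that every $a_i$ is non-negative.

In case (i), we have $a_2\ge0$, and we use $qa_{i+1}=a_i-\lambda_i$ for $i=2,\dots,n$. In case (ii), we have $a_n\ge0$, and we use $a_i=\lambda_i+qa_{i+1}$ for $i=n-1,\dots,1$. ∎

For $n\le3$, one of the two sign conditions always holds. We thus recover the known cones for $\mathrm{Sp}_4$ and $\mathrm{Sp}_6$ [Ko19]. The next case needs two further inequalities.

**Theorem 4.1.3.** *The zip cone of $\mathrm{Sp}_8$ consists of the weakly decreasing $\lambda\in\mathbb R^4$ satisfying*
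$$\begin{aligned}
f_1&=q^3\lambda_1+\lambda_2+q\lambda_3+q^2\lambda_4\le0,\\
f_2&=q^2\lambda_1+q\lambda_2+\lambda_3+q\lambda_4\le0,\\
f_3&=q\lambda_1+q^2\lambda_2+q\lambda_3+\lambda_4\le0,\\
f_4&=q\lambda_1+q^2\lambda_2+q^3\lambda_3+\lambda_4\le0.
\end{aligned}$$

*Proof.* The forms $f_1$ and $f_4$ are those of Proposition 4.1.2. By (4.1.1), $\sum\eta_i$ is at least $\lambda_1-\lambda_3/q$ and at least $\lambda_2-\lambda_4/q$. Substituting these bounds in the trace identity gives $f_2\le0$ and $f_3\le0$.

For the converse, put $s=1+q+q^2$. The following diagonal matrices show that $v_0,\dots,v_5$ lie in $\mathcal C_4$.

| | $A-qB$ | $A$ | $B$ |
|---|---|---|---|
| $v_0$ | $(1,0,0,-q)$ | $(1,0,0,0)$ | $(0,0,0,1)$ |
| $v_1$ | $(s,-q^3,-q^3,-q^3)$ | $(s,0,q^2,q+q^2)$ | $(0,q^2,q+q^2,s)$ |
| $v_2$ | $(1+q,0,-q^2,-q^2)$ | $(1+q,0,0,q)$ | $(0,0,q,1+q)$ |
| $v_3$ | $(1,1,-q,-q)$ | $(1,1,0,0)$ | $(0,0,1,1)$ |
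| $v_4$ | $(1,1,0,-q-q^2)$ | $(1+q,1,0,0)$ | $(1,0,0,1+q)$ |
| $v_5$ | $(1,1,1,-qs)$ | $(s,1+q,1,0)$ | $(1+q,1,0,s)$ |

Scalar matrices show that $h=(-1,-1,-1,-1)$ also lies in $\mathcal C_4$.

Modulo $\mathbb Rh$, the weakly decreasing vectors form the cone over a triangle, with coordinates $(\lambda_1-\lambda_2,\lambda_2-\lambda_3,\lambda_3-\lambda_4)$. Its vertices are represented by $v_1$, $v_3$ and $v_5$. The points $v_2$, $v_4$ and $v_0$ lie on the sides $v_1v_3$, $v_3v_5$ and $v_1v_5$, respectively. So the four triangles $v_0v_iv_{i+1}$, for $1\le i\le4$, cover it.

Consequently, any weakly decreasing $\lambda$ can be written as
$$\lambda=av_0+bv_i+cv_{i+1}+dh$$
for some $i$, with $a,b,c\ge0$ and $d\in\mathbb R$. The form $f_i$ vanishes on $v_0$, $v_i$ and $v_{i+1}$, and $f_i(h)<0$. Hence $f_i(\lambda)\le0$ forces $d\ge0$, and then $\lambda\in\mathcal C_4$. ∎

### 4.2. Unitary groups

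Let $G=\mathrm{GL}_n$ and $L=\mathrm{GL}_r\times\mathrm{GL}_s$, with $r+s=n$. At a split prime $\sigma^*=q$, and the problem reduces to the symplectic one.

**Corollary 4.2.1.** *In the split case, $\lambda\in\mathcal C_{\rm zip}$ if and only if there is $c\in\mathbb R$ with*
$$(\lambda_1-c,\dots,\lambda_r-c)\in\mathcal C_r,\qquad (c-\lambda_n,\dots,c-\lambda_{r+1})\in\mathcal C_s .$$

*Proof.* An $I$-dominant $\eta$ is dominant for $G$ exactly when $\eta_r\ge e\ge\eta_{r+1}$ for some real $e$. Subtract the scalar $e$ from both matrices of spectrum $\eta$, and change the sign of their second blocks. The assertion follows from Theorems 3.2.2 and 4.1.1, with $c=(1-q)e$. ∎

With Subsection 4.1, this gives explicit cones for all $r,s\le4$.

At an inert prime, $\sigma^*\eta=-q(\eta_n,\dots,\eta_1)$. For $n=3$ and $n=4$, compare the next result with [IK, GK22].

**Theorem 4.2.2.** *In the inert case of signature $(n-1,1)$, with $n\ge3$,*
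$$\mathcal C_{\rm zip}=\{\lambda:\lambda_1\ge\dots\ge\lambda_{n-1},\ \ (q-1)\lambda_1+\lambda_{n-1}\le q\lambda_n\}.$$

*Proof.* By Theorem 3.2.2, $\lambda$ lies in the cone exactly when there is a weakly decreasing $\eta\in\mathbb R^n$ such that
$$(\lambda_1,\dots,\lambda_{n-1})=\operatorname{sp}(A+qB),\qquad \lambda_n=\eta_n+q\eta_1,$$
where $\operatorname{sp}A=(\eta_1,\dots,\eta_{n-1})$ and $\operatorname{sp}B=(\eta_2,\dots,\eta_n)$.

In this situation $\lambda_1\le(q+1)\eta_1$. Testing on a lowest eigenvector of $B$ gives $\lambda_{n-1}\le\eta_1+q\eta_n$. Therefore
$$(q-1)\lambda_1+\lambda_{n-1}\le q^2\eta_1+q\eta_n=q\lambda_n .$$

Conversely, let $\lambda$ satisfy the stated conditions. Put $\eta_{i+1}=\lambda_i/(q+1)$ for $1\le i\le n-2$. Define $\eta_1$ and $\eta_n$ by
$$\eta_1+q\eta_n=\lambda_{n-1},\qquad q\eta_1+\eta_n=\lambda_n .$$
Then
$$\eta_1=\frac{q\lambda_n-\lambda_{n-1}}{q^2-1}\ge\frac{\lambda_1}{q+1}=\eta_2,\qquad
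\eta_n=\frac{\lambda_{n-1}-\eta_1}{q}\le\frac{\lambda_{n-1}}{q+1}\le\eta_{n-1}.$$
So $\eta$ is dominant. Now take $A=\operatorname{diag}(\eta_2,\dots,\eta_{n-1},\eta_1)$ and $B=\operatorname{diag}(\eta_2,\dots,\eta_{n-1},\eta_n)$. ∎

### 4.3. Even orthogonal groups

Let $G=\mathrm{SO}_{2m+2}$ and $L=\mathbb G_m\times\mathrm{SO}_{2m}$, with $m\ge2$. Write weights as $\lambda=(\lambda_0,\lambda_1,\dots,\lambda_m)$. Such a weight is $I$-dominant when $\lambda_1\ge\dots\ge\lambda_{m-1}\ge|\lambda_m|$, and dominant when also $\lambda_0\ge\lambda_1$.

A bar will denote the change of sign of the last coordinate. The automorphism $\theta$ is trivial if $G$ is split, and is the bar operation otherwise.

**Theorem 4.3.1.** *Suppose that $G$ is split with $m$ odd, or non-split with $m$ even. Then $\mathcal C_{\rm zip}$ consists of the $I$-dominant $\lambda$ satisfying*
$$(q-1)\lambda_1+(q+1)\lambda_0\le0,\qquad (q-1)(\lambda_{m-1}+q|\lambda_m|)+(q^2+1)\lambda_0\le0 .$$
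*In the other two cases it is defined by $I$-dominance and the first inequality.*

The last two cases are of Hasse type, and are covered by [GIK].

*Proof.* On weights of $\mathrm{SO}_{2m}$, the operation $\dagger$ is trivial for $m$ even and is the bar operation for $m$ odd. Put $u=-\lambda_0/(q-1)$. By Theorem 3.2.2, $\lambda$ lies in the cone exactly when $(\lambda_1,\dots,\lambda_m)=\operatorname{sp}(A+qB)$ for real skew-symmetric matrices $A,B$ with
$$\operatorname{sp}A=\eta=(\eta_1,\dots,\eta_m),\qquad \eta_1\le u .$$
Here $\operatorname{sp}B=\bar\eta$ in the first two cases, and $\operatorname{sp}B=\eta$ in the others.

In every case $\lambda_1\le(q+1)\eta_1$, which gives the first inequality. When $\operatorname{sp}B=\eta$ this is sufficient, as we may take $A=B$. From now on, assume $\operatorname{sp}B=\bar\eta$ and put $\Lambda=A+qB$.

*Necessity.* Let $Y$ be skew-symmetric with $\operatorname{sp}Y=\xi$. The Hermitian operator $iY$ on $\mathbb C^{2m}$ has isotropic eigenvectors $e_{\pm j}$ with eigenvalues $\pm\xi_j$. We choose them by transporting a fixed basis by an element of $\mathrm{SO}(2m)$. Consider the maximal isotropic subspaces
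$$Y^+=\langle e_1,\dots,e_m\rangle,\qquad Y^-=\langle e_{-1},\dots,e_{-(m-1)},e_m\rangle .$$
On $Y^+$ the eigenvalues of $iY$ are $\xi_1,\dots,\xi_m$. On $Y^-$ they are all at most $\xi_m$.

The parity of the dimension of the intersection of two maximal isotropic subspaces depends only on their $\mathrm{SO}_{2m}$-orbits. Since $\dim(Y^+\cap Y^-)=1$, both $\Lambda^+\cap A^-$ and $\Lambda^+\cap B^-$ are non-zero. Choose unit vectors $v$ and $v'$ in these two intersections. Testing on $v$ gives
$$\lambda_m\le\eta_m+q\eta_1.\tag{4.3.1}$$

Let $Z\subseteq\Lambda^+$ be a plane containing $v$ and $v'$. The compression of $i\Lambda$ to $Z$ has trace at least $\lambda_{m-1}+\lambda_m$. Using an orthonormal basis containing $v$, the corresponding trace for $iA$ is at most $\eta_1+\eta_m$. Using one containing $v'$, the trace for $iB$ is at most $\eta_1-\eta_m$. Hence
$$\lambda_{m-1}+\lambda_m\le(1+q)\eta_1+(1-q)\eta_m.\tag{4.3.2}$$
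Adding $q-1$ times (4.3.1) to (4.3.2) gives
$$\lambda_{m-1}+q\lambda_m\le(q^2+1)\eta_1\le(q^2+1)u .$$
Conjugation by a reflection changes the signs of $\lambda_m$ and $\eta_m$. So the same bound holds with $-\lambda_m$, and the second inequality follows.

*Sufficiency.* By the same symmetry, assume $\lambda_m\ge0$. We construct $A$ and $B$ in block diagonal form. On the first $m-2$ coordinate planes let them agree, with parameters $\lambda_j/(q+1)\le u$.

On the remaining four-dimensional space use $\mathfrak{so}(4)=\mathfrak{su}(2)\oplus\mathfrak{su}(2)$. An element with spectrum $(\xi_1,\xi_2)$ has components of lengths $\xi_1+\xi_2$ and $\xi_1-\xi_2$. The bar operation exchanges these lengths.

Put $a=\lambda_{m-1}+\lambda_m$ and $b=\lambda_{m-1}-\lambda_m$. We seek $x,y\ge0$ with $(x+y)/2\le u$ such that blocks of $A$ and $B$, with lengths $(x,y)$ and $(y,x)$, give a block of $A+qB$ with lengths $(a,b)$.

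If $a\le qb$, take
$$x=\frac{qb-a}{q^2-1},\qquad y=\frac{qa-b}{q^2-1},$$
and give corresponding components the same direction. Then $x+qy=a$ and $y+qx=b$. Moreover, $(x+y)/2=\lambda_{m-1}/(q+1)\le u$ by the first inequality.

If $a\ge qb$, take
$$x=\frac{a-qb}{q^2+1},\qquad y=\frac{qa+b}{q^2+1}.$$
Give the first components the same direction and the second components opposite directions. Then $x+qy=a$ and $y-qx=b$. Moreover, $(x+y)/2=(\lambda_{m-1}+q\lambda_m)/(q^2+1)\le u$ by the second inequality.

In both cases $B$ is conjugate to $A$ by an orthogonal matrix of determinant $-1$, and all eigenvalues of $iA$ are at most $u$. Thus $A$ and $B$ have the required spectra. ∎
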